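# The collapse threshold, time and profile for a nonlinear Schrödinger model with weak gain and loss

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the focusing cubic nonlinear Schrödinger (NLS) equation with linear gain or loss $\gamma$ and weak nonlinear gain $\delta>0$, on the line or on a long periodic interval. The initial pulse is generic and may have any size. Let $\eta$ be the largest soliton amplitude in its scattering data. We prove that, as $\delta\to0$, collapse is separated from decay by $\gamma/\delta=-2\eta^2/3$. Above this value we determine the collapse time to leading order. We also show that, up to the singularity, the solution stays close to a hyperbolic secant of peak density $3/[8\delta(T_{\max}-t)]$. The previously proposed separatrix, defined by the mean power, fails for every periodic datum other than a plane wave. The proof includes a justification of adiabatic soliton perturbation theory in the presence of large radiation.

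## I. Introduction

This paper concerns the fate of localized pulses in the NLS model

$$
iu_t+\tfrac12u_{xx}+|u|^2u=i\gamma u+i\delta|u|^2u,\qquad u(x,0)=u_0(x). \tag{1}
$$

It is posed on the circle $\mathcal Q_L=\mathbb R/2L\mathbb Z$, $L\ge1$, or on the line $\mathcal Q_\infty=\mathbb R$. In optics, the real constants $\gamma$ and $\delta$ account for linear and nonlinear amplification or absorption. We write $\rho=|u|^2$ and $j=\operatorname{Im}(\bar uu_x)$. The power and the energy are

$$
m=\int\rho\,dx,\qquad E=\tfrac12\int(|u_x|^2-\rho^2)\,dx .
$$

Anastassi et al. [1], following Achilleos et al. [2], showed that for $\delta>0$ a nonzero periodic solution collapses whenever $\gamma>\gamma^*$, with

$$
\gamma^*=-\frac{\delta\,m(u_0)}{2L},\qquad T_{\max}\le\frac1{2\gamma}\log\Big(1-\frac{\gamma}{\gamma^*}\Big). \tag{2}
$$

Supported by simulations, they proposed that solutions decay for $\gamma<\gamma^*$. The estimate (2) is exact for plane waves. For a localized pulse it gives no information as $L\to\infty$.

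On the line, finite- or infinite-time blow-up is known for powers below the cubic one [3]. Particular collapsing solutions, near whose singularity dispersion is negligible, were constructed in [4–6]. These works do not decide whether a prescribed pulse collapses.

A prediction is available from the formal perturbation theory of Kaup and of Karpman and Maslov [7–9], according to which a soliton amplitude obeys

$$
\dot\eta=2\gamma\eta+\tfrac43\delta\eta^3 . \tag{3}
$$

The equilibrium of (3) corresponds to the pulse of Pereira and Stenflo [10], and collapse under cubic gain was examined formally and numerically in [11]. The rigorous results closest to (3) that we know concern data near a single soliton [12], perturbations of the defocusing equation [13], or the unperturbed focusing equation [14]. For a general pulse, one must also exclude that the radiation condenses into new solitons. Moreover, an approximation on the time scale $1/\delta$ does not by itself imply collapse, since the power has to double infinitely often at fixed $\delta$.

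We resolve both difficulties. The outcome is an asymptotically sharp threshold and collapse time in place of (2), both independent of $L$. We also prove decay below the threshold, and obtain the rate and profile of collapse above it.

Section II contains the statements, Section III the proofs, and Section IV a discussion of what remains open.

## II. Analytical considerations

For $u_0\in H^2(\mathcal Q_L)$, Eq. (1) has a unique maximal solution in $C([0,T_{\max}),H^2)$, which depends continuously on $u_0,\gamma,\delta$. If $T_{\max}<\infty$, its $H^1$ norm diverges [15], and we speak of collapse. The case $\gamma=\delta=0$ is called the integrable equation.

*Spectral data.* For $f\in L^2(\mathbb R)$ and $\lambda=\xi+iy$, $y>0$, consider the Zakharov–Shabat system [16] in the form

$$
\phi_x=\begin{pmatrix}0&f\\-\bar f&2i\lambda\end{pmatrix}\phi . \tag{4}
$$

The solution with $\phi(-\infty)=(1,0)$ tends to $(a(\lambda;f),0)$ at $+\infty$. The function $a$ is analytic, satisfies $|a|\le1$, and has the canonical factorization

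$$
a(\lambda)=\prod_k\frac{2\lambda+c_k-i\eta_k}{2\lambda+c_k+i\eta_k}\;\exp\Big(-i\int\frac{d\sigma(p)}{p+2\lambda}\Big). \tag{5}
$$

Here $\eta_k>0$ and $c_k\in\mathbb R$ are the soliton amplitudes and velocities, and the measure $\sigma\ge0$ describes the radiation. For $f\in H^2$ one has the trace formulas (see [17, Sec. 2] for this regularity)

$$
m=\sigma(\mathbb R)+2\sum_k\eta_k,\qquad E=\tfrac12\int p^2d\sigma+\sum_k\big(\eta_kc_k^2-\tfrac13\eta_k^3\big). \tag{6}
$$

On the circle, $a_L(\lambda;f)$ denotes the trace of the transfer matrix of (4) over one period. We set $a_\infty=a$.

We call $a$, or $f$, *regular* if the product in (5) is finite, the $c_k$ are distinct, and $\sigma$ has a bounded density. For $f\in L^1$, this means that $a$ has no real zeros and that its zeros are simple, with distinct real parts. This is the generic situation (cf. [18]), and it involves no smallness.

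*Gain-loss regimes.* Fix a regular $u_0\in H^2(\mathbb R)$. Let $L_n\to\infty$, where $L_n=\infty$ is allowed. Let $u_{0,n}$ be bounded in $H^2(\mathcal Q_{L_n})$, with $\|u_{0,n}-u_0\|_{L^2(-L_n,L_n)}\to0$. Denote by $u_n$ the solution with this datum and parameters $\gamma_n,\delta_n$, and by $T_n$ its lifespan. No relation between $L_n$ and $\delta_n$ is assumed.

**Theorem II.1.** *Let $\delta_n\to0^+$ and $\gamma_n/\delta_n\to g\in\mathbb R$. Let $\eta=\max_k\eta_k$ for $u_0$, with $\eta=0$ if there are no solitons.*

1. *(Collapse time). Suppose that $\eta>0$ is attained by only one $k$, and that $g>-\frac23\eta^2$. Then $T_n<\infty$ for large $n$, and*
$$
\delta_nT_n\to\tau_*=\frac1{4g}\log\Big(1+\frac{3g}{2\eta^2}\Big), \tag{7}
$$
*where $\tau_*=3/(8\eta^2)$ if $g=0$.*

2. *(Rate and profile). In the same case, put $\mu=\big[3/(8\delta_n(T_n-t))\big]^{1/2}$. For every $\nu>0$ there is $\tau_1<\tau_*$ such that, for large $n$ and all $t\in[\tau_1/\delta_n,T_n)$,*
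$$
\inf_{\vartheta,x_0}\big\|\mu^{-1}u_n(x_0+x/\mu,t)-e^{i\vartheta}\operatorname{sech}x\big\|_{H^1(-\mu L_n,\mu L_n)}\le\nu .
$$

3. *(Decay). If $g<-\frac23\eta^2$, then for large $n$ the solution is global and $\|u_n(t)\|_{H^1}\le C_ne^{\gamma_nt}$.*

4. *(Longer lifespan). If $\eta=0$ or $g=-\frac23\eta^2$, then $\delta_nT_n\to\infty$.*

The first stage of the evolution is described by an averaging theorem, valid for all signs of $\gamma$ and $\delta$.

**Theorem II.2.** *Let $\varepsilon_n\to0^+$ and $(\gamma_n,\delta_n)/\varepsilon_n\to(g,d)$. Evolve the spectral data of $u_0$ by*

$$
\frac{d\eta_k}{d\tau}=2g\eta_k+\tfrac43d\,\eta_k^3,\qquad c_k(\tau)=c_k,\qquad\sigma_\tau=e^{2g\tau}\sigma . \tag{8}
$$

*If this solution exists on $[0,\tau_1]$, then for large $n$ the $u_n$ exist and are uniformly bounded in $H^2$ on $[0,\tau_1/\varepsilon_n]$. For $\tau\le\tau_1$, the values of $a_{L_n}$, $m$ and $E$ at $u_n(\tau/\varepsilon_n)$ converge to those given by (5), (6) and (8).*

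The next statement requires neither small $\delta$ nor large $L$, and includes data on a finite background.

**Proposition II.3.** *Let $L<\infty$ and $\delta>0$. If $u_0\in H^2(\mathcal Q_L)$ is not of the form $he^{ikx}$, $h\in\mathbb C$, then the solution collapses for all $\gamma$ in a neighborhood of $\gamma^*$.*

Finally, we specialize to the algebraically decaying data of [1].

**Corollary II.4.** *The datum $u_0=A\ell/(\ell^2+x^2)$, $\ell>0$, is regular with no soliton if $0<A<\frac12$. It is regular with exactly one soliton if $\frac12<A<\frac32$. Theorem II.1 applies in both cases.*

*Summary of the regimes.* In the second quadrant of the $(\gamma,\delta)$-plane, the sector $-\frac23\eta^2<\gamma/\delta<0$ belongs asymptotically to the collapse regime, although $\gamma^*/\delta\to0$. At $\gamma=0$, the bound $L/(\delta m)$ from (2) is replaced by the asymptotic value $3/(8\delta\eta^2)$. In the fourth quadrant, the averaged flow drives every soliton amplitude towards $\sqrt{-3\gamma/(2\delta)}$, while the radiation grows at the linear rate.

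The pulse $1/(1.3+2x^2)$ simulated in [1] has $A\approx0.62$. For it, (6) gives $\frac23\eta^2\le m^2/6<0.1$. The decay observed there at $\gamma/\delta=-1$ therefore lies below both thresholds and cannot distinguish between them.

## III. Proofs of the results

### A. Background

*A priori bounds.* The integrable equation conserves $m$, $E$, $a_L$ and

$$
H=\int\big(|u_{xx}|^2-6\rho|u_x|^2-\rho_x^2+2\rho^3\big)dx .
$$

Along (1), each such functional $G$ obeys $\dot G=G'(u)[\gamma u+\delta\rho u]$. For $H$, this follows by approximation with smooth solutions. While $m$ and $E$ are bounded above, the Gagliardo–Nirenberg inequality bounds $\|u\|_{H^1}$ and $H-\|u_{xx}\|_2^2$, uniformly in $L$. It also gives

$$
|\dot m|+|\dot E|\le C(|\gamma|+|\delta|),\qquad|\dot H|\le C(|\gamma|+|\delta|)(1+\|u_{xx}\|_2^2). \tag{9}
$$

*Solitons.* Put $F=E+m^3/24$. The variational characterization and nondegeneracy of the soliton [19] imply that, on the line,

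$$
\inf_{\vartheta,x_0}\|f-e^{i\vartheta}\operatorname{sech}(\cdot-x_0)\|_{H^1}^2\le CF(f)\qquad\text{if }m(f)=2 . \tag{10}
$$

*Jost solutions.* Let $e^{2i\lambda x}\psi$ solve (4) with $\psi(+\infty)=(0,1)$. Then $\partial_x|\phi|^2=-4y|\phi_2|^2$ and $\partial_x|\psi|^2=4y|\psi_1|^2$. Hence $|\phi|,|\psi|\le1$, and $\|\phi_2\|_2^2=\|\psi_1\|_2^2=(1-|a|^2)/(4y)$. Variation of constants gives $a'(f)[k]=\int(k\phi_2\psi_2+\bar k\phi_1\psi_1)$, so

$$
|a'(f)[k]|\le\min\big(\|k\|_1,\;y^{-1/2}\|k\|_2\big). \tag{11}
$$

If $(f,-\bar f)$ in (4) is replaced by any pair $(q_1,q_2)$, every solution satisfies $\partial_x|\phi|^2\le(|q_1|+|q_2|)^2|\phi|^2/(4y)$. Forward transfer matrices are therefore entire functions of $(q_1,q_2)\in L^2\times L^2$, bounded on bounded sets uniformly in the interval. By Cauchy's estimates, the same holds for their derivatives. Across a gap of length $D$ where $f=0$, the transfer matrix is

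$$
\operatorname{diag}(1,e^{2i\lambda D})\to\operatorname{diag}(1,0)\qquad(D\to\infty). \tag{12}
$$

*Opening the circle.* Let $f_n$ be bounded in $H^2(\mathcal Q_{L_n})$, with finite $L_n\to\infty$. Its $H^2$ norm on a suitable arc of length $\sqrt{L_n}$ tends to zero. Take a cutoff $\chi_n$, varying on this scale, which vanishes on the middle quarter of the arc and equals one outside the middle half. We regard $\chi_nf_n$ as a function on the line. By (12), $a_{L_n}(f_n)-a(\chi_nf_n)\to0$. The same construction works in $H^1$.

Suppose that $u_n$ solves (1) with datum $f_n$ and $\gamma_n,\delta_n\to0$. Let $v_n$ solve the integrable equation on $\mathbb R$ with datum $\chi_nf_n$. Then, on bounded time intervals,

$$
\|(1-\chi_n)u_n\|_{H^1}+\|\chi_nu_n-v_n\|_{H^1}\to0 . \tag{13}
$$

Indeed, the balance law $\rho_t+j_x=2\gamma\rho+2\delta\rho^2$ shows that the power in the middle half of the arc remains $o(1)$. Thus $\chi_nu_n$ solves the integrable equation up to $o(1)$ in $L^2$. Gronwall's inequality in $L^2$ and interpolation with the $H^2$ bounds give (13). If $L_n=\infty$, take $\chi_n=1$.

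**Lemma III.1.** *If $\kappa=\min(\|f\|_2/\sqrt y,\;\|f\|_\infty/y)\le\frac12$, then $a(\lambda;f)\neq0$ and, with the unitary Fourier transform,*

$$
\log a=-i\int\frac{|\hat f(p)|^2}{p+2\lambda}\,dp+O\Big(\frac{\kappa^2\|f\|_2^2}{y}\Big),\qquad\Big|\operatorname{Re}\frac{a'(f)[f]}{a}\Big|\le4\log\frac1{|a|}.
$$

*Proof.* Put $\mathcal R=(\partial_x-2i\lambda)^{-1}$. The ratio $z=\phi_2/\phi_1$ solves $z=-\mathcal R\bar f-\mathcal R(fz^2)$. By Young's inequality, $k\mapsto\mathcal R(fk)$ has norm at most $\kappa/2$ on $L^2$ and on $L^\infty$. A contraction argument gives $\|z\|_\infty\le\kappa$ and $\|z+\mathcal R\bar f\|_2\le\frac12\kappa^2\|z\|_2$. The first claim follows from $\log a=\int fz$.

The derivative $z'$ of $z$ in the direction $f$ solves $z'=z-2\mathcal R(fzz')$, so $\|z'\|_2\le\frac43\|z\|_2$. The second claim follows by differentiating

$$
\log\frac1{|a|}=2y\int\frac{|z|^2}{1+|z|^2}\,dx .\qquad\blacksquare
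$$

Set $X(f)=gf+d|f|^2f$ and

$$
K_R(f)=\iint_{|x-x'|<R}|f(x)|^2|f(x')|^2\,dx\,dx' .
$$

**Lemma III.2.** *Let $f_n$ be bounded in $H^2(\mathcal Q_{L_n})$. Along a subsequence there are profiles $v^\alpha\in H^2(\mathbb R)$, with $\sum_\alpha\|v^\alpha\|_{H^2}^2\le C$, and a finite measure $\varsigma\ge0$, such that*

$$
a_{L_n}\big(f_n+\theta X(f_n)\big)\to e^{(1+\theta g)^2r}\prod_\alpha a\big(v^\alpha+\theta X(v^\alpha)\big),\qquad r=-i\int\frac{d\varsigma(p)}{p+2\lambda}. \tag{14}
$$

*The convergence is $C^1$ in $\theta\in[-1,1]$. Moreover, $K_R(f_n)\to\sum_\alpha K_R(v^\alpha)$, and $m(f_n)$, $E(f_n)$ converge to the values (6) belonging to the limit at $\theta=0$.*

*Proof.* After opening the circle, we may work on the line. The profile decomposition [20] gives

$$
f_n=\sum_{\alpha\le J}v^\alpha(\cdot-x_n^\alpha)+e_n^J .
$$

Here the distances between centers diverge, $e_n^J(\cdot+x_n^\alpha)\rightharpoonup0$ for $\alpha\le J$, and $\lim_J\limsup_n\|e_n^J\|_\infty=0$. Up to translation, the $v^\alpha$ are all the nonzero weak limits of translates of $f_n$. Sobolev norms decouple, and the remainder does not contribute to $K_R$ or to $\int\rho^2$ as $J\to\infty$.

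Let $\varsigma$ be a weak limit of $|\hat e_n^J|^2dp$, as $n\to\infty$ and then $J\to\infty$. These measures have bounded fourth moments. Therefore

$$
m(f_n)\to\sum_\alpha m(v^\alpha)+\varsigma(\mathbb R),\qquad E(f_n)\to\sum_\alpha E(v^\alpha)+\tfrac12\int p^2d\varsigma .
$$

For fixed $J$, the remainder tends to zero in $L^2$ on slowly growing intervals around the centers. Up to $o(1)$ in $L^2$, the function $f_n$ thus consists of truncated profiles and pieces of $e_n^J$, separated by growing gaps. By (12),

$$
a(f_n)=a(e_n^J)\prod_{\alpha\le J}a(v^\alpha)+o(1).
$$

The same applies to $f_n+\theta X(f_n)$, whose remainder is $(1+\theta g)e_n^J+O(\|e_n^J\|_\infty^2)$ in $L^2$. Lemma III.1 now gives (14). The uniform bounds on second derivatives give $C^1$ convergence and allow termwise differentiation of the product. Finally, the expressions (6) are additive under products. ∎

We call $(\{v^\alpha\},\varsigma)$ a *configuration*.

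### B. Slow evolution of the spectral data

Call a profile *coherent with velocity $c$* if all its $c_k$ equal $c$ and its measure $\sigma$ is supported in $\{c\}$.

**Lemma III.3.** *Let $v\ne0$ be an $H^2$ solution of the integrable equation on $\mathbb R$. If $v(\cdot+x_i,t_i)$ converges in $L^2$ for some $t_i\to\infty$ and $x_i\in\mathbb R$, then $v$ is coherent.*

*Proof.* Both $\phi$ and $e^{2i(\lambda x+\lambda^2t)}\psi$ satisfy the second Lax equation

$$
\phi_t=\begin{pmatrix}\frac i2\rho&\lambda v+\frac i2v_x\\-\lambda\bar v+\frac i2\bar v_x&2i\lambda^2-\frac i2\rho\end{pmatrix}\phi .
$$

This is classical for Schwartz solutions and extends by continuity. Consequently $W=|\phi|^2$ obeys

$$
(\partial_t-2\xi\partial_x)W=-4y\operatorname{Im}(v\bar\phi_1\phi_2).
$$

The Cauchy–Schwarz inequality yields

$$
\|W(\cdot-2\xi t,t)-W(\cdot,0)\|_1\le2t\sqrt{ym(1-|a|^2)} .
$$

Both functions on the left decrease from $1$ to $|a|^2<1$. Since $W(\cdot+x_i,t_i)$ converges uniformly, for each $\beta<1$ the left side at time $t_i$ is at least $\beta(1-|a|^2)|x_i+2\xi t_i|-C_\beta$. Hence $x_i/t_i$ has a finite limit point $c$, and

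$$
(1-|a(\xi+iy)|^2)(c+2\xi)^2\le4ym .
$$

Thus $|a|\to1$ as $y\to0$, locally uniformly for $-2\xi\ne c$. By (5), $\sigma$ is supported in $\{c\}$.

At a zero of $a$, the two Lax solutions are proportional, so $|\phi|/|\psi|=\mathrm{const}\cdot e^{-2y(x+2\xi t)}$. At $(x_i,t_i)$ the left side has a finite nonzero limit. Therefore $-2\xi=c$. ∎

**Proof of Theorem II.2.** In Steps 1–3 we assume the $H^2$ bound on $[0,\tau_1/\varepsilon_n]$. Step 4 removes this assumption.

*Step 1: almost every configuration is coherent.* Put $a_n(\lambda,\tau)=a_{L_n}(\lambda;u_n(\tau/\varepsilon_n))$ and $b_n=\partial_\tau a_n$. These functions are analytic and locally bounded in $\lambda$, uniformly in $n$ and $\tau$. Along a subsequence, $a_n\to a$ locally uniformly, with $a(\cdot,0)=a(\cdot;u_0)$.

We use an empirical measure, in the spirit of [21]. Consider the maps

$$
\tau\mapsto\Big(\tau,\;b_n(\cdot,\tau),\;\big(K_R(u_n(\tau/\varepsilon_n+l))\big)_{R,l=0,1,2,\dots}\Big),
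$$

with entries set to zero at times beyond $\tau_1/\varepsilon_n$. They take values in a fixed compact metrizable space. Let $\Pi$ be a weak limit of the images of Lebesgue measure, and denote the coordinates by $(\tau,b,K_{R,l})$. The $\tau$-marginal of $\Pi$ is Lebesgue measure, and

$$
a(\lambda,\tau'')-a(\lambda,\tau')=\int_{\{\tau'\le\tau\le\tau''\}}b(\lambda)\,d\Pi . \tag{15}
$$

Every point of $\operatorname{supp}\Pi$ with $\tau<\tau_1$ arises from a sequence of times, to which we apply Lemma III.2. This gives a configuration for which $a(\cdot,\tau)$ and $b$ are the value and the derivative of the limit in (14) at $\theta=0$. By (13) and weak continuity of the integrable flow, the profiles $l$ time units later are the integrable evolutions $v^\alpha(l)$. Hence

$$
\Delta_{R,l}:=\lim_{R'\to\infty}K_{R',l}-K_{R,l}=\sum_\alpha\big[m(v^\alpha)^2-K_R(v^\alpha(l))\big],
$$

a sum of nonnegative terms.

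The shift by $l$ changes the slow time by $\varepsilon_nl\to0$. Thus $\int\Delta_{R,l}\,d\Pi$ is independent of $l$, and it tends to zero as $R\to\infty$. Choose $R_k$ so that it is at most $4^{-k}$. Fatou's lemma gives

$$
\liminf_{l\to\infty}\sum_{k\ge1}2^k\Delta_{R_k,l}<\infty\qquad\Pi\text{-almost everywhere}.
$$

Along some sequence $l\to\infty$, each $v^\alpha(l)$ is therefore tight up to translations. Being bounded in $H^2$, it is precompact in $L^2$ up to translations. By Lemma III.3, all profiles are coherent at almost every point. We fix one such configuration at each of these points.

*Step 2: no new structures form.* Suppose that $a(\cdot,\tau_0)$ is regular, with $N$ zeros. For $\tau$ near $\tau_0$, these continue as $N$ simple zeros with distinct real parts. Call them *principal*, and let $B_\tau$ be the product of their factors in (5). Each principal zero belongs to one profile. By coherence, no profile carries two of them.

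Define the *excess* of a profile $v$ as $m(v)-2\eta_k$ if it carries the $k$th principal zero, and as $m(v)$ otherwise. It is nonnegative by (6). Let $s=s(\tau')$ be the supremum of all excesses in the chosen configurations with $\tau\in[\tau_0,\tau']$. We claim that $s(\tau')=0$ for some $\tau'>\tau_0$.

We first show that these configurations satisfy

$$
|\operatorname{Re}(\bar ab)|\le C\qquad\text{for }y\ge4s, \tag{16}
$$

with $C$ independent of $s$ and $\lambda$. By (14),

$$
b=2gra+e^r\sum_\alpha a'(v^\alpha)[X(v^\alpha)]\prod_{\alpha'\ne\alpha}a(v^{\alpha'}),
$$

where $|e^r|\le1$ and $|a(v^\alpha)|\le1$. There are three contributions.

- The cubic parts of $X$ contribute at most $|d|\sum_\alpha\|v^\alpha\|_3^3\le C$, by (11).
- Nonprincipal profiles have power at most $y/4$. By Lemma III.1, their linear parts and the term $2gra$ together contribute at most $4|g||a|^2\log(1/|a|)\le C$.
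- For a principal profile $v$ of velocity $c$, formula (6) gives $E(e^{-icx}v)\le-\eta_k^3/3$, so $F(e^{-icx}v)\le m(v)^2s/8$. By (10) and scaling, $v$ is a soliton, whose $L^1$ norm is $\pi$, plus a function of $L^2$ norm $O(\sqrt s)$. Then (11) gives $|a'(v)[v]|\le\pi+C\sqrt{s/y}\le C$.

This proves (16). With (15), we obtain

$$
\big||a(\lambda,\tau)|^2-|a(\lambda,\tau_0)|^2\big|\le C(\tau'-\tau_0)\qquad\text{for }\tau\in[\tau_0,\tau'],\;y\ge4s(\tau'). \tag{17}
$$

Suppose that the claim fails. Take $\tau_i'\downarrow\tau_0$ and put $s_i=s(\tau_i')>0$. Choose a profile of excess at least $s_i/2$ at a time $\tau_i\in[\tau_0,\tau_i']$, and let $c^{(i)}$ be its velocity. Introduce the variable $\zeta$ by $2\lambda=-c^{(i)}+s_i\zeta$.

By Montel's theorem, along a subsequence the functions $a(\cdot,\tau_i)/B_{\tau_i}$ and $a(\cdot,\tau_0)/B_{\tau_0}$ converge in this variable to analytic functions $\mathsf a$ and $\mathsf a_0$. Regularity at $\tau_0$ gives $\inf|\mathsf a_0|>0$. The products $B_{\tau_i}$ and $B_{\tau_0}$ have a common limit. It is a Blaschke product of degree at most $N$, and so is not identically zero.

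By (17), $|\mathsf a|=|\mathsf a_0|$ for $\operatorname{Im}\zeta>8$. Hence $\mathsf a/\mathsf a_0$ is a unimodular constant, and $\inf|\mathsf a|>0$ on the whole upper half-plane.

On the other hand, let $\sigma_i$ be the radiation power of the chosen profile, and let $\eta'$ run over its nonprincipal amplitudes. Then $s_i/2\le\sigma_i+2\sum\eta'\le s_i$. At $\zeta=iY$, coherence gives

$$
\Big|\frac{a(\cdot,\tau_i)}{B_{\tau_i}}\Big|\le e^{-\sigma_i/(s_iY)}\prod_{\eta'}\Big|\frac{Y-\eta'/s_i}{Y+\eta'/s_i}\Big| .
$$

If $\max\eta'/s_i$ has a positive limit point, then $\mathsf a$ has a zero. Otherwise $|\mathsf a(iY)|\le e^{-1/(2Y)}$ for all $Y>0$. Both alternatives contradict $\inf|\mathsf a|>0$, and the claim follows.

*Step 3: the averaged equations.* On $[\tau_0,\tau']$ all excesses vanish. By (10), almost every configuration then consists of exactly $N$ solitons, and $a=B_\tau e^r$.

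Let $q$ be a soliton of amplitude $\eta_k$. The simple zero of $a(q+\theta X(q))$ depends smoothly on $\theta$. Its velocity is constant, because the potential is real after removal of a linear phase, and the zeros of a real potential are symmetric about the imaginary axis.

Let $\eta_k(\theta)$ be its amplitude. The smooth function $m(q+\theta X(q))-2\eta_k(\theta)$ is nonnegative and vanishes at $\theta=0$, so it is $O(\theta^2)$. By (6), the other factors in (5) multiply to $1+O(\theta^2)$. Furthermore,

$$
\eta_k'(0)=g\int|q|^2+d\int|q|^4=2g\eta_k+\tfrac43d\,\eta_k^3 .
$$

Equation (15) therefore gives, for almost every $\tau$,

$$
\partial_\tau a=e^r\sum_k\big(2g\eta_k+\tfrac43d\,\eta_k^3\big)\partial_{\eta_k}B_\tau+2gra .
$$

Evaluation at the principal zeros yields the first two equations of (8). Division by $a$ for large $y$ then yields $\partial_\tau r=2gr$, which is the third.

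The flow (8) preserves regularity. The set of times up to which $a$ agrees with (8) is closed and contains $0$, and we have shown that it extends to the right. Hence it is all of $[0,\tau_1]$. The limit is independent of the subsequence, and Lemma III.2 gives the convergence of $m$ and $E$.

*Step 4: the $H^2$ bound.* Choose $\Lambda$ so that the limiting $m$ and $E$ are at most $\Lambda-1$ on $[0,\tau_1]$. Stop $u_n$ when its power or energy first reaches $\Lambda$. Until then, (9) bounds $u_n$ in $H^2$ and makes $m,E$ uniformly Lipschitz in $\tau$.

Suppose that the slow stopping times accumulate at some $\bar\tau\le\tau_1$. Steps 1–3 apply on every shorter interval. With the Lipschitz bound, they give $m,E\le\Lambda-1+o(1)$ at the stopping times, a contradiction. ∎

### C. Collapse regime

The functional $\mathcal F=8F/m^3$ is invariant under $u\mapsto\mu u(\mu x,\mu^2t)$. This scaling preserves $\delta$, and replaces $\gamma$ by $\mu^2\gamma$ and $L$ by $L/\mu$. We shall show that $\mathcal F$, once small, remains small until collapse.

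The next lemma combines a virial inequality, a one-dimensional interaction Morawetz identity (cf. [22]), and a Darboux factorization (cf. [23]).

**Lemma III.4.** *Let $v$ be an $H^2$ solution of the integrable equation on $\mathbb R$, with $m=2$ and $F\le2\nu$. Let $\langle\cdot\rangle$ be the mean over $0\le t\le1/\nu$. Then, uniformly in $v$ as $\nu\to0$,*

$$
\langle F'(v)[\rho v]\rangle\le\tfrac83F+o(\nu).
$$

*Proof.* Direct differentiation gives

$$
F'(v)[\rho v]=\int\big(\tfrac34\rho_x^2+j^2-2\rho^3+\rho^2\big)dx . \tag{18}
$$

Assume first that $\int j=0$. We use the completion of the square that underlies the sharp Gagliardo–Nirenberg inequality. Put

$$
M=\int_{-\infty}^x\rho\,dx'-1,\qquad w=v_x+Mv,\qquad h=\rho+M^2-1 .
$$

From $M_x=\rho$ and $M_t=-j$, one finds

$$
\|w\|_2^2=2F,\quad\bar vw=\tfrac12h_x+ij,\quad\int\bar vw=0,\quad iw_t+\tfrac12w_{xx}+\rho w=0 . \tag{19}
$$

Let $V=\int(|v_x|^2-\frac12\rho^2)$. Then $\int\rho^2=\frac43+2V-4F$, and

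$$
\int h_x^2=\int(\rho_x^2-2\rho^3+4M^2\rho^2),\qquad\int\rho h^2=\int(\rho^3+2M^2\rho^2-2\rho^2)+\tfrac{16}{15}.
$$

These identities turn (18) into

$$
F'(v)[\rho v]=\tfrac83F+\tfrac13\int(\rho_x^2-\rho^3)-\tfrac43V+\int\big(\tfrac5{12}h_x^2+j^2-\tfrac56\rho h^2\big). \tag{20}
$$

The last integral is at most $\frac53\int\rho|w|^2$. We estimate the means of the last three terms, using

$$
j_t+\big(|v_x|^2-\tfrac12\rho^2-\tfrac14\rho_{xx}\big)_x=0,\qquad\|j\|_1\le\|v\|_2\|w\|_2=O(\sqrt\nu).
$$

(a) We have $\frac d{dt}\int Mj=\frac12\int(\rho_x^2-\rho^3)$. Hence $\langle\int(\rho_x^2-\rho^3)\rangle=O(\nu^{3/2})$.

(b) Let $x_0(t)$ be a center supplied by (10), with $x_0(0)=0$, and put $R=\nu^{-3/4}$. The integral of $\rho$ against a cutoff at scale $R$ changes by $O(\nu^{1/4})$ during the time $1/\nu$. Thus $|x_0(t)|\le R/2$.

Choose $\Phi$ such that $0\le\Phi'\le1$, $\Phi'=1$ on $[-R,R]$, $\Phi'=0$ outside $[-2R,2R]$, and $|\Phi'''|\le CR^{-2}$. Since $\int_{|x|>R}\rho^2=O(\nu^2)$,

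$$
V\ge\frac d{dt}\int\Phi j-C(R^{-2}+\nu^2).
$$

As $\int j=0$,

$$
\Big|\int\Phi j\Big|\le\|(\Phi-\Phi(x_0))v\|_2\|w\|_2\le C(1+R\sqrt\nu)\sqrt\nu .
$$

Therefore $\langle V\rangle\ge-C\nu^{5/4}$.

(c) Put $\mathcal H=-\frac12\partial_x^2-\operatorname{sech}^2x$ and $\mathcal D=\partial_x+\tanh x$. Then $\mathcal D^*\mathcal D=2\mathcal H+1$ and $\mathcal D\mathcal D^*=1-\partial_x^2$. Every $w_0\perp\operatorname{sech}$ can thus be written as $\mathcal D^*k$ with $\|k\|_{H^1}=\|w_0\|_2$, and

$$
e^{-it\mathcal H}w_0=\mathcal D^*e^{it\partial_x^2/2}k .
$$

The free $L^4_tL^\infty_x$ Strichartz estimate [15] gives

$$
\int_0^S\!\!\int\operatorname{sech}^2x\,|e^{-it\mathcal H}w_0|^2\,dx\,dt\le C\sqrt S\,\|w_0\|_2^2 .
$$

On any time interval of fixed length $S$, after a translation, (10) and continuous dependence give $\|\rho-\operatorname{sech}^2\|_\infty\le C_S\sqrt\nu$. By (19) and Duhamel's formula, $w$ is then within $C_S\nu$ in $L^2$ of such a linear solution. Summing over these intervals gives

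$$
\Big\langle\int\rho|w|^2\Big\rangle\le C\nu S^{-1/2}+C_S\nu^{3/2}.
$$

Since $S$ is arbitrary, this mean is $o(\nu)$.

This proves the lemma for zero momentum, and also shows that $\langle\int j^2\rangle=o(\nu)$ in that case. In general, $v$ is a Galilean boost with velocity $c$ of a zero-momentum solution $v_0$, and $F(v)=F(v_0)+c^2$. Only $j=j_0+c\rho$ changes in (18). Since $\int\rho^2=\frac43+O(\sqrt\nu)$,

$$
\int j^2\le3\int j_0^2+\tfrac32c^2\int\rho^2\le3\int j_0^2+\tfrac83c^2 .
$$

The general case follows. ∎

**Proof of Theorem II.1, parts 1 and 2.** Apply Theorem II.2 with $\varepsilon_n=\delta_n$ and $d=1$. By (8),

$$
\frac d{d\tau}\eta_k^{-2}=-4g\,\eta_k^{-2}-\tfrac83 .
$$

The largest amplitude diverges at the time (7), while the others remain bounded. By (6), the limiting values satisfy $m\to\infty$ and $\mathcal F\to0$ as $\tau\uparrow\tau_*$. Fix a small $\nu$, and choose $\tau_1\in(\tau_*-\nu,\tau_*)$ at which

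$$
\mathcal F<\nu,\qquad|g|<\nu^2m^2,\qquad m^{-2}<\nu .
$$

*Estimates while $\mathcal F\le2\nu$.* Consider $u_n$ from $t=\tau_1/\delta_n$ until $\mathcal F$ first reaches $2\nu$. Rescale to power 2 and open the circle. For large $n$, (10) places the rescaled solution within $O(\sqrt\nu)$ of a hyperbolic secant in $H^1$. Consequently,

$$
\|u_n\|_\infty^2=\tfrac14m^2\big(1+O(\sqrt\nu)\big),\qquad\dot m=\tfrac13\delta_nm^3\big(1+O(\sqrt\nu)\big). \tag{21}
$$

In particular, $m$ increases. The rescaled circle therefore remains long and $|\gamma_n|\le\nu^2\delta_nm^2$ persists, so (21) holds throughout this interval.

The rescaled solution is also bounded in $H^2$. At a given time, normalize $m=2$ and put $Z=\|u_{xx}\|_2^2$. The leading term of $H'(u)[\rho u]$ is at most $6\int\rho|u_{xx}|^2$. The other terms are $O(1+Z^{3/4})$. Thus

$$
\dot H\le\delta_n\big[(6+C\sqrt\nu)Z+C(1+Z^{3/4})\big],\qquad\frac{5H\dot m}{m}\ge\delta_n\big[(\tfrac{20}3-C\sqrt\nu)Z-C\big].
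$$

Since $6<20/3$, the scale-invariant quantity $H/m^5$ decreases whenever it exceeds an absolute constant. Its initial value is bounded by Theorem II.2.

*The level $2\nu$ is never reached.* Suppose that it is reached for infinitely many $n$. Start at the last earlier time at which $\mathcal F=\nu$, and rescale so that $m=2$ at that time. The rescaled coefficient satisfies $|\gamma_n|\le4\nu^2\delta_n$. By (9), the exit takes longer than $1/\nu$ for large $n$. Hence $\langle\dot{\mathcal F}\rangle>0$.

On the other hand,

$$
\delta_n^{-1}\dot{\mathcal F}=\frac8{m^3}\Big(F'(u)[\rho u]-\frac{6F}m\int\rho^2\Big)+O(\nu^2).
$$

The $H^2$ bound allows us to use (13). Up to an error tending to zero with $n$, we may replace $u$ on the right by an integrable solution on the line with $m=2$. Lemma III.4 gives

$$
\limsup_{n\to\infty}\delta_n^{-1}\langle\dot{\mathcal F}\rangle\le\tfrac83\nu-4\nu+o(\nu)<0,
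$$

a contradiction.

*Conclusion.* Formula (21) now holds on all of $[\tau_1/\delta_n,T_n)$, and forces $T_n<\infty$. Since $\mathcal F$ is bounded, divergence of the $H^1$ norm requires $m\to\infty$. Integrating backwards from $T_n$, we obtain

$$
m^{-2}=\tfrac23\delta_n(T_n-t)\big(1+O(\sqrt\nu)\big).
$$

It follows that $|\delta_nT_n-\tau_*|\le C\nu$ and $\mu=\frac m2(1+O(\sqrt\nu))$. As $\nu$ is arbitrary, both assertions follow. ∎

### D. Decay regime

**Proof of Theorem II.1, parts 3 and 4.** In both cases (8) is globally solvable. Theorem II.2 then gives $\delta_nT_n\to\infty$, which is part 4.

If $g<-\frac23\eta^2$, the limiting $m$ and $E$ tend to zero as $\tau\to\infty$. Thus $\|u_n(\tau_1/\delta_n)\|_{H^1}$ is as small as we wish, provided $\tau_1$ and then $n$ are large. For small $H^1$ norm, the functional $\mathcal N=m+2E$ is comparable to $\|u\|_{H^1}^2$. Uniformly in $L$,

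$$
\dot{\mathcal N}=2\gamma_n\mathcal N+O\big((|\gamma_n|+\delta_n)\mathcal N^2\big).
$$

Since $\gamma_n/\delta_n\to g<0$, this gives $\dot{\mathcal N}\le\gamma_n\mathcal N$. Smallness persists, the solution is global, and $\mathcal N$ is integrable in time. The displayed equation then yields $\mathcal N\le C_ne^{2\gamma_nt}$. ∎

### E. Plane waves and algebraic data

**Proof of Proposition II.3.** The mean power $P=m/(2L)$ satisfies

$$
\dot P=2P(\gamma+\delta P)+\frac\delta L\int(\rho-P)^2dx .
$$

For $\gamma=\gamma^*=-\delta P(0)$, this implies $P\ge P(0)$. If $P$ is constant, then $\rho\equiv P(0)$. The local balance law gives $j_x=0$, so $u_0$ is a plane wave.

Otherwise $\gamma+\delta P(t_0)>0$ at some $t_0<T_{\max}$. By continuous dependence, this remains true for all $\gamma$ near $\gamma^*$. The inequality $\dot P\ge2P(\gamma+\delta P)$ then forces collapse, as in [1,2]. ∎

**Proof of Corollary II.4.** Klaus and Shaw [24] proved that the eigenvalues of a smooth, nonnegative, integrable, single-hump potential are simple and purely imaginary. Their number is the number of integers $k\ge1$ with $(k-\frac12)\pi<\int u_0$. Here $\int u_0=\pi A$, so it remains only to exclude real zeros of $a$.

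We have $a(0)=\cos\pi A\ne0$. For real $\lambda\neq0$, the unit vector

$$
\big(2\operatorname{Re}\bar\phi_1\phi_2,\;2\operatorname{Im}\bar\phi_1\phi_2,\;|\phi_1|^2-|\phi_2|^2\big)
$$

rotates about the axis $(0,-u_0(x),\lambda)$. Its angle with this axis changes by at most the total angle swept by the axis, which is $2\arctan(u_0(0)/|\lambda|)<\pi$. A zero of $a$ would carry the vector from one pole to the other, a change of $\pi$. ∎

## IV. Discussion and conclusions

For weak gain and loss, the fate of a generic localized pulse in model (1) is decided by its largest soliton. The radiation may carry most of the initial power, yet it creates no further solitons on the time scale $1/\delta$. Above the threshold, the largest soliton eventually dominates and keeps its shape up to the singularity. In this limit the collapsing core, which was compared with a Peregrine profile in [1], is a hyperbolic secant.

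Theorems II.1 and II.2 give no rate of convergence, because their proofs use compactness. They exclude real zeros of $a$, and bound states of solitons with a common velocity. The latter occur for the algebraic data with $A>\frac32$. For soliton-free data and $g\ge0$, we have shown only that the lifespan is much longer than $1/\delta$.

For pulses on a fixed nonzero background, Proposition II.3 shows that collapse persists strictly below $\gamma^*$, but it does not locate the threshold. Doing so would require an averaging theory for the modulationally unstable background, which remains open.

## References

[1] Z. A. Anastassi, G. Fotopoulos, D. J. Frantzeskakis, T. P. Horikis, N. I. Karachalios, P. G. Kevrekidis, I. G. Stratis, and K. Vetas, arXiv:1702.08085.

[2] V. Achilleos, S. Diamantidis, D. J. Frantzeskakis, T. P. Horikis, N. I. Karachalios, and P. G. Kevrekidis, Physica D **316**, 57 (2016).

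[3] T. Cazenave, S. Correia, F. Dickstein, and F. B. Weissler, arXiv:1506.00294.

[4] T. Cazenave, Y. Martel, and L. Zhao, arXiv:1805.06415.

[5] T. Cazenave, Z. Han, and Y. Martel, J. Dynam. Differential Equations **33**, 941 (2021).

[6] N. Kita, *Existence of blowing-up solutions to some Schrödinger equations including nonlinear amplification with small initial data*, OCAMI Preprint Series (2020).

[7] D. J. Kaup, SIAM J. Appl. Math. **31**, 121 (1976).

[8] V. I. Karpman and E. M. Maslov, Sov. Phys. JETP **46**, 281 (1977).

[9] Yu. S. Kivshar and B. A. Malomed, Rev. Mod. Phys. **61**, 763 (1989).

[10] N. R. Pereira and L. Stenflo, Phys. Fluids **20**, 1733 (1977).

[11] S. Popp, O. Stiller, E. Kuznetsov, and L. Kramer, Physica D **114**, 81 (1998).

[12] W. K. Abou Salem, arXiv:0710.0660.

[13] P. Deift and X. Zhou, Acta Math. **188**, 163 (2002).

[14] M. Borghese, R. Jenkins, and K. D. T.-R. McLaughlin, Ann. Inst. H. Poincaré C **35**, 887 (2018).

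[15] T. Cazenave, *Semilinear Schrödinger Equations* (Amer. Math. Soc., 2003).

[16] V. E. Zakharov and A. B. Shabat, Sov. Phys. JETP **34**, 62 (1972).

[17] H. Koch and D. Tataru, Duke Math. J. **167**, 3207 (2018); arXiv:1607.02534.

[18] R. Beals and R. R. Coifman, Comm. Pure Appl. Math. **37**, 39 (1984).

[19] T. Cazenave and P.-L. Lions, Comm. Math. Phys. **85**, 549 (1982); M. I. Weinstein, Comm. Pure Appl. Math. **39**, 51 (1986).

[20] P. Gérard, ESAIM Control Optim. Calc. Var. **3**, 213 (1998); T. Hmidi and S. Keraani, Int. Math. Res. Not. **2005**, 2815.

[21] C. Mukherjee and S. R. S. Varadhan, Ann. Probab. **44**, 3934 (2016).

[22] F. Planchon and L. Vega, Ann. Sci. Éc. Norm. Supér. **42**, 261 (2009).

[23] S.-M. Chang, S. Gustafson, K. Nakanishi, and T.-P. Tsai, SIAM J. Math. Anal. **39**, 1070 (2007).

[24] M. Klaus and J. K. Shaw, Phys. Rev. E **65**, 036607 (2002); SIAM J. Math. Anal. **34**, 759 (2003).
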